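\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sd}{\mathbb{S}^d}
\newcommand{\x}{\mathbf{x}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\allowdisplaybreaks[1]

\title[Sobolev spaces and Stolarsky's discrepancy in $L_p$]{Sobolev spaces on the sphere and the generalized Stolarsky discrepancy in every $L_p$ norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brauchart and Dick proved that the superpositions of the truncated powers $(\x\cdot\z-t)_+^{\beta-1}$ with square-integrable potential form the Sobolev space of index $s=\beta+(d-1)/2$ on $\Sd$. We determine the sharp Sobolev indices for potentials in $L_q$ over the whole range of $q$. In particular, every H\"older function of order greater than $s$ has a bounded potential. It follows that the generalized $L_1$ discrepancy of any $N$ points is at least $c_\eps N^{-s/d-\eps}$.

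For spherical caps we show that the $\eps$ cannot be removed when $p<2$. The same construction lowers the power of the logarithm in Beck's upper bound for the cap discrepancy on all odd-dimensional spheres.

The main step is a reverse local smoothing inequality that holds down to $L_1$. Its proof uses the local smoothing and cone square function theorems, due to Guth, Wang and Zhang for $d=2$ and contained in recent preprints of OpenAI and Temur for $d\ge3$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Throughout, $d\ge2$, $\Sd$ is the unit sphere of $\R^{d+1}$, and $\sigma_d$ is its rotation invariant probability measure. We write $C(\z;t)=\{\x\in\Sd:\x\cdot\z\ge t\}$ for spherical caps and give $\Sd\times[-1,1]$ the measure $\mathrm d\sigma_d\dd t$. For $\beta>1/2$ we put $s=\beta+(d-1)/2$ and
\begin{align*}
T_\beta f(\z,t)&=\int_{\Sd}f(\x)\,(\x\cdot\z-t)_+^{\beta-1}\dd\sigma_d(\x),\\
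T_\beta^*g(\x)&=\int_{-1}^1\int_{\Sd}g(\z,t)\,(\x\cdot\z-t)_+^{\beta-1}\dd\sigma_d(\z)\dd t .
\end{align*}
One calls $g$ a \emph{potential} of $T_\beta^*g$. Let $\HH_{\beta,q}$ be the space of functions with a potential in $L_q$, normed by the infimum of $\|g\|_q$. The \emph{local discrepancy} of $\mathcal P_N=\{\x_1,\dots,\x_N\}$ and its least $L_p$ norm are
\[
\Delta_{\mathcal P_N,\beta}(\z,t)=\frac1N\sum_{j=1}^N(\x_j\cdot\z-t)_+^{\beta-1}-T_\beta1(\z,t),\qquad
D_{p,\beta}(N)=\inf_{\mathcal P_N}\|\Delta_{\mathcal P_N,\beta}\|_p .
\]
The case $\beta=1$ is the spherical cap discrepancy. We call $p\in[1,\infty]$ \emph{admissible} if this norm is finite, that is, if $\beta\ge1$ or $p<1/(1-\beta)$.

Stolarsky's invariance principle \cite{St} expresses $\|\Delta_{\mathcal P_N,1}\|_2^2$ through the sum of the mutual distances of the points. Brauchart and Dick \cite{BD} extended it to all $\beta>1/2$. Their main theorem identifies $\HH_{\beta,2}$ with the Sobolev space $\mathbb H^s(\Sd)$. Combined with the optimal spherical designs of \cite{BRV}, it gives
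\begin{equation}\label{eq:L2}
D_{2,\beta}(N)\asymp N^{-s/d}.
\end{equation}
They also introduced the $L_p$ discrepancy and the $L_q$ potential norm, but did not estimate them. The $L_2$ theory has since been extended to positive definite kernels \cite{BDM} and to projective spaces \cite{Sk2}. For caps it now includes explicit constants \cite{BB} and explicit point sets of optimal order on $\mathbb S^2$ \cite{BMO}.

Less is known for $p\ne2$, even for caps. One has $D_{p,1}(N)\asymp N^{-1/2-1/(2d)}$ for $2\le p<\infty$, by Beck's lower bound \cite{Be1} and the upper bounds of \cite{BCCGT,Sk1}. For $p=\infty$, Beck \cite{Be2} proved
\begin{equation}\label{eq:Beck}
D_{\infty,1}(N)\le C\,N^{-1/2-1/(2d)}(\log N)^{1/2},
\end{equation}
which to our knowledge has not been improved; cf.\ \cite{BEGLM}. For $p<2$ we know of no lower bound close to \eqref{eq:L2} that holds for all point sets. For half-planes the analogous $L_1$ bound fails by a power of $N$ \cite{BC}.

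The purpose of this paper is to extend the theorem of Brauchart and Dick to all admissible exponents and to determine the polynomial order of $D_{p,\beta}(N)$ for $p<2$. We also improve \eqref{eq:Beck}. The results are stated in the next four subsections and proved in Section~\ref{sec:proofs} and the Appendix.

\subsection{The smoothness of the spaces $\HH_{\beta,q}$}

Let $\A$ be the operator that multiplies spherical harmonics of degree $n$ by $n+(d-1)/2$. Let $W_q^\gamma$ be the Sobolev space with norm $\|\A^\gamma F\|_q$, so that $W_2^s=\mathbb H^s(\Sd)$. Put
\[
a(p)=\max\Big\{0,\ (d-1)\Big(\frac1p-\frac12\Big),\ \frac{d-1}2-\frac dp\Big\},\qquad
b(p)=\max\Big\{0,\ (d-1)\Big(\frac12-\frac1p\Big)\Big\}.
\]

\begin{thm}\label{thm:spaces}
Let $d\ge2$ and $\beta>1/2$, let $p$ be admissible, and let $1/p+1/q=1$. For every $\eps>0$ there are continuous inclusions
\[
W_q^{\,s+b(p)+\eps}\subset\HH_{\beta,q}\subset W_q^{\,s-a(p)-\eps}.
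\]
Each inclusion is false for every $\eps<0$. In particular, $\HH_{\beta,q}$ is one of the spaces $W_q^\gamma$ only if $q=2$.
\end{thm}

Thus $W_q^{s+\eps}\subset\HH_{\beta,q}$ for all $2\le q\le\infty$. For $q=2$ the proof works with $\eps=0$ and recovers the theorem of \cite{BD}.

\subsection{The generalized discrepancy for $p<2$}

\begin{thm}\label{thm:lower}
Let $d\ge2$, $\beta>1/2$ and $\eps>0$. There is $c=c(d,\beta,\eps)>0$ such that every $N$-point configuration on $\Sd$ satisfies
\[
\|\Delta_{\mathcal P_N,\beta}\|_1\ge c\,N^{-s/d-\eps}.
\]
Hence, by \eqref{eq:L2}, $D_{p,\beta}(N)=N^{-s/d+o(1)}$ for all $1\le p\le2$.
\end{thm}

\subsection{Upper bounds for the spherical cap discrepancy}

\begin{thm}\label{thm:upper}
\textup{(a)} If $d\ge2$ and $1\le p<2$, then $D_{p,1}(N)=o(N^{-1/2-1/(2d)})$ as $N\to\infty$.

\textup{(b)} If $d\ge3$ is odd, there are $C,c>0$, depending only on $d$, such that
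\[
D_{\infty,1}(N)\le C\,N^{-1/2-1/(2d)}(\log N)^{1/2-c}\qquad\text{for all }N\ge2 .
\]
\end{thm}

By (a), Beck's lower bound is false in $L_p$ for every $p<2$, and the $\eps$ in Theorem~\ref{thm:lower} cannot be omitted.

The point sets are slightly jittered lattices whose orientation varies over the sphere. Jittered lattices on the torus were studied in $L_2$ by Chen and Travaglini \cite{CT}. In (a) the orientations produce a compression of wave packets of the kind used by C.~Fefferman \cite{Fe}, and we find them by a category argument, following K\"orner \cite{Ko}. In (b) they come from a complex structure, which recalls Bourgain's bounded harmonics on $\mathbb S^3$ \cite{Bo}.

\begin{rmk}
We do not determine the factor $N^{o(1)}$ for $p<2$, the true power of the logarithm for $p=\infty$, or all cases $\eps=0$ of Theorem~\ref{thm:spaces}. We do not improve \eqref{eq:Beck} for even $d$.
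\end{rmk}

\subsection{A reverse local smoothing inequality}

Theorems~\ref{thm:spaces} and \ref{thm:lower} use two deep results on waves in $\R^d$. Theorem~\ref{thm:upper} uses neither. Let $|D|=\sqrt{-\Delta}$ and $q_0=2d/(d-1)$.

\medskip\noindent\textbf{(LS)} \emph{If $2\le p<\infty$ and $\gamma>a(p)$, then $\|e^{\pm it|D|}g\|_{L_p(\R^d\times[1,2])}\le C\|g\|_{W_p^\gamma(\R^d)}$.}

\medskip\noindent\textbf{(SF)} \emph{Let $\omega_\theta$ be $R^{-1/2}$-separated unit vectors. Let $F_\theta$ be Schwartz functions on $\R^{d+1}$ with spectrum in
$\{(\xi,\eta):\tfrac12\le|\xi|\le2,\ |\xi/|\xi|-\omega_\theta|\le CR^{-1/2},\ |\eta+|\xi||\le C/R\}$.
Then $\|\sum_\theta F_\theta\|_{q_0}\le C_\eps R^\eps\|(\sum_\theta|F_\theta|^2)^{1/2}\|_{q_0}$ for every $\eps>0$.}

\medskip
For $d=2$ both are due to Guth, Wang and Zhang \cite[Theorems 1.1 and 1.2]{GWZ}. For $d\ge3$ we rely on preprints of 2026. There (LS) is due to OpenAI (see \cite[Theorem 1.1]{Wa}), and Temur \cite[Theorem 1]{Te2} deduced (SF) from statements in the same OpenAI manuscript.

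By scaling and dyadic summation, (LS) holds on any bounded time interval. In the same way, if $g$ has spectrum in $\frac12\le|\xi|\le2$, then
\begin{equation}\label{eq:LS}
\|e^{-it|D|}g\|_{L_{q_0}(\R^d\times[-R,R])}\le C_\eps R^{1/q_0+\eps}\|g\|_{q_0}.
\end{equation}

\begin{thm}\label{thm:reverse}
Let $1<p<2$, $\eps>0$ and $\psi\in C_c^\infty(\{\frac12<|\xi|<2\})$. Let $R\ge2$, let $g\in L_p(\R^d)$ be supported in $\{|x|\le R\}$, and put $f=\psi(D)g$. Then, with $C$ independent of $g$ and $R$,
\[
\|f\|_p\le CR^\eps\Big(\frac1R\int_R^{2R}\|e^{-it|D|}f\|_p^p\dd t\Big)^{1/p}+CR^{-1}\|g\|_p .
\]
\end{thm}

For $p\ge2d/(d+1)$ this follows from \eqref{eq:LS} by duality. Below that exponent the dual estimate is false and a different argument is needed. This range gives the left inclusion of Theorem~\ref{thm:spaces} for $q>q_0$, and with it Theorem~\ref{thm:lower}. The rest of Theorem~\ref{thm:spaces} follows from known wave estimates and Lemma~\ref{lem:wave} below.

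\section{Proofs}\label{sec:proofs}

We write $X\lesssim Y$ for $X\le CY$, where $C$ may depend on $d,\beta,p,\eps$ and on fixed cutoff functions. We begin with three auxiliary results.

Let $\Pi_\lambda$ be the span of the eigenfunctions of $\A$ with eigenvalues in $[\lambda/2,2\lambda]$. We use the standard facts that $\|f\|_r\lesssim\lambda^{d/p-d/r}\|f\|_p$ on $\Pi_\lambda$ for $p\le r$ (Nikolskii's inequality), and that for $\psi\in C_c^\infty(0,\infty)$ the operators $\psi(\A/\lambda)$ are uniformly bounded on $L_p$, $1\le p\le\infty$.

\begin{lem}\label{lem:wave}
Let $I\subset(0,\pi)$ be a compact interval, $1\le p\le\infty$ and $M>0$. For $f\in\Pi_\lambda$,
\begin{align}
\|T_\beta f\|_p&\lesssim\lambda^{-s}\|\cos(\phi\A)f\|_{L_p(\Sd\times[0,4\pi])},\label{eq:Tup}\\
\|e^{\pm i\phi\A}f\|_{L_p(\Sd\times I)}&\lesssim\lambda^s\|T_\beta f\|_p+\lambda^{-M}\|f\|_p .\label{eq:Tlow}
\end{align}
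\end{lem}

\begin{proof}
Put $\nu=(d-1)/2$. By the Funk--Hecke formula, $T_\beta$ multiplies harmonics of degree $n$ by
\[
m_n(t)=c\int_t^1(u-t)^{\beta-1}P_n^{(d)}(u)(1-u^2)^{\nu-1/2}\dd u,
\]
where $P_n^{(d)}$ is the Gegenbauer polynomial with $P_n^{(d)}(1)=1$. By the Mehler--Dirichlet formula \cite[18.10.1]{DLMF},
\[
P_n^{(d)}(u)(1-u^2)^{\nu-1/2}=c'\int_0^\pi(\cos\phi-u)_+^{\nu-1}\cos((n+\nu)\phi)\dd\phi .
\]
The integral in $u$ is now a beta integral. With $w(\phi)=\cos(\phi\A)f(\z)$ we obtain
\begin{equation}\label{eq:formula}
T_\beta f(\z,t)=\frac{2^\nu\,\Gamma(\nu+1)\Gamma(\beta)}{\pi\,\Gamma(s)}\int_0^\pi(\cos\phi-t)_+^{s-1}w(\phi)\dd\phi .
\end{equation}
The function $w$ is even and $4\pi$-periodic, with frequencies in $\pm[\lambda/2,2\lambda]$. Choose a Schwartz function $\kappa$ whose Fourier transform is supported in $[1/4,4]$ and equals $1$ on $[1/2,2]$. Put $\kappa_\lambda=\lambda\kappa(\lambda\,\cdot)$.

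Let $k_r(\phi)=(\cos\phi-\cos r)^{s-1}1_{|\phi|<r}$. Since $\cos\phi-\cos r=2\sin\frac{r-\phi}2\sin\frac{r+\phi}2$ and $s>1$, we have $|k_r^{(j)}(\phi)|\lesssim(r-|\phi|)^{s-1-j}$ for $|\phi|<r\le\pi$. Split off the part of $k_r$ within $1/\lambda$ of $\pm r$ and use the vanishing moments of $\kappa$ on the rest. This gives
\[
|k_r*\kappa_\lambda(\phi)|\lesssim\lambda^{1-s}\big(1+\lambda\big||\phi|-r\big|\big)^{-2}.
\]
As $\int k_rw=\int(k_r*2\operatorname{Re}\kappa_\lambda)\,w$, Schur's test yields \eqref{eq:Tup}.

For $\phi_0\in I$ we have $e^{i\phi_0\A}f(\z)=2\int\kappa_\lambda(\phi_0-\phi)w(\phi)\dd\phi$. Insert a cutoff $\chi\in C_c^\infty(0,\pi)$ that equals $1$ near $I$. The error is $O(\lambda^{-M}\|f\|_p)$. Define $h\in C_c^\infty(-1,1)$ by $h(\cos\phi)=\chi(\phi)\kappa_\lambda(\phi_0-\phi)$. Its Riemann--Liouville derivative of order $s$ satisfies
\[
h(u)=\frac1{\Gamma(s)}\int_{-1}^u(u-t)^{s-1}h^{(s)}(t)\dd t,\qquad
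|h^{(s)}(t)|\lesssim\frac{\lambda^{1+s}}{(1+\lambda|t-\cos\phi_0|)^{1+s}} .
\]
By \eqref{eq:formula}, $\int_0^\pi h(\cos\phi)w(\phi)\dd\phi$ is a constant multiple of $\int_{-1}^1h^{(s)}(t)\,T_\beta f(\z,t)\dd t$. Schur's test gives \eqref{eq:Tlow} for the plus sign. The minus sign follows by conjugation.
\end{proof}

Until the end of the proof of Theorem~\ref{thm:reverse} we work in $\R^{d+1}$, with points $X=(x,t)$, $x=(x_1,x')$, and with the measure $\mathrm dx\dd t/R$. Let $R^{-1/2}\le\delta<2R^{-1/2}$. For a unit vector $\omega$ near $e_1$ and $\delta\le\rho\le1$, put
\[
B_\omega(\rho)=\Big\{(x,t):\ |x\cdot\omega-t|\le\frac\rho\delta,\quad|x'-t\omega'|\le\frac1\delta,\quad|t|\le\frac1{\rho\delta}\Big\}.
\]
Writing $x=t\omega+y$, where $|y|\lesssim1/\delta$, one checks that
\begin{equation}\label{eq:boxes}
B_\omega(\rho)\subset CB_{\tilde\omega}(\rho)\qquad\text{if }|\omega-\tilde\omega|\lesssim\rho .
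\end{equation}
The next lemma is a consequence of (LS) of a familiar kind; compare \cite{Te1} for $d=3$. The first half of its proof is C\'ordoba's argument \cite{Co}.

\begin{lem}\label{lem:max}
For $\Lambda\ge1$ let $M_\Lambda w(X)$ be the supremum over $\omega$ of the mean of $|w|$ on $X+\Lambda B_\omega(\delta)$. Then $\|M_\Lambda w(\cdot,t)\|_{L_d(\R^d)}\lesssim(\Lambda R)^\eps\|w\|_d$ for every $t$.
\end{lem}

\begin{proof}
We may take $t=0$. Let $y\mapsto\omega(y)$ be measurable, let $D_\omega$ be the section of $B_\omega(\delta)$ at $t=0$, and put $r=q_0/2=d/(d-1)$. The operator $Sg=\delta^{d-1}\int g(y)1_{y+D_{\omega(y)}}\dd y$ is bounded on $L_1$.

Suppose that the plates at $y$ and $\tilde y$ meet, and put $n=|(y-\tilde y)\cdot\omega(y)|$. Then $|y-\tilde y|\lesssim1/\delta$, and for large $n$ the plates make an angle $\gtrsim n\delta$. So the kernel of $S^*S$ is $O(\delta^{d-1}/(1+n))$. By Schur's test and interpolation, $S$ has norm $O(\log R)$ on $L_r$. By scaling, the same holds for averages over dilated plates, and hence for Schwartz weights adapted to them.

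Let $\widehat\varphi_\omega$ be a bump function centred at $\omega$, of width $c/\Lambda$ in the direction $\omega$ and $c\delta/\Lambda$ in the orthogonal directions. After normalization, $|e^{-it|D|}\varphi_\omega|\ge1$ on $\Lambda B_\omega(\delta)$, and $|\varphi_\omega|$ is bounded by a Schwartz weight adapted to $\Lambda D_\omega$. For $g\ge0$, the Hilbert space valued form of \eqref{eq:LS} gives
\begin{align*}
\Big\|\int g(y)1_{(y,0)+\Lambda B_{\omega(y)}(\delta)}\dd y\Big\|_r
&\lesssim\Lambda(\Lambda R)^\eps\Big\|\int g(y)|\varphi_{\omega(y)}(\cdot-y)|^2\dd y\Big\|_{L_r(\R^d)}\\
&\lesssim(\Lambda R)^{2\eps}\Lambda^{d+1}\delta^{1-d}\|g\|_r .
\end{align*}
Since $|\Lambda B_\omega(\delta)|\asymp\Lambda^{d+1}\delta^{1-d}$, this is the dual of the assertion.
\end{proof}

The third lemma is a discrete form of Marstrand's projection theorem, with Kaufman's proof (cf.\ \cite[Chapter 9]{Ma}).

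\begin{lem}\label{lem:cover}
Let $V\subset\R^d$ be a convex body. Let $\mathcal S$ be a finite set of affine functions, of diameter at most $R$ in the norm $\|\ell\|=\sup_V|\ell|$. Suppose that $\bigcup_{\ell\in\mathcal S}[\ell(z)-1,\ell(z)+1]$ has length at most $H$ for all $z$ in at least half of $V$. Then $\mathcal S$ is covered by balls with centres $\ell_i\in\mathcal S$ and radii $r_i\ge1$ such that $\sum r_i\lesssim H\log R$.
\end{lem}

\begin{proof}
Choose a measure $\mu$ on $\mathcal S$ of maximal mass subject to $\mu(B(\ell,r))\le r$ for all $\ell\in\mathcal S$ and $r=1,2,4,\dots$. By maximality, each point of $\mathcal S$ lies in a ball for which equality holds. Vitali's lemma gives a cover with $\sum r_i\le3\mu(\mathcal S)$.

The proportion of $z\in V$ with $|\ell(z)-\tilde\ell(z)|\le2$ is $O(1/(1+\|\ell-\tilde\ell\|))$. Hence the mean over $z\in V$ of $(\mu\times\mu)\{|\ell(z)-\tilde\ell(z)|\le2\}$ is $O(\mu(\mathcal S)\log R)$. By the Cauchy--Schwarz inequality, the same quantity is $\gtrsim\mu(\mathcal S)^2/H$ on half of $V$. So $\mu(\mathcal S)\lesssim H\log R$.
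\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reverse}]
We sort the wave packets of $f$ by density, in the spirit of the atomic decomposition of Chang and R.~Fefferman \cite{CF} and of the greedy selection in \cite{Te1}. We then test the wave against the level that dominates in $L_p$. The difficulty is that the denser levels may carry nearly all of the energy. We overcome it with a test function that does not concentrate on their supports.

We may assume that $\eps$ is small, $R$ is large, $\|g\|_p=1$ and $\|f\|_p\ge R^{-1}$. Put $L=R^\eps$, and write $\lessapprox$ for an inequality up to a factor $C_\eps L^{O(1)}$. We shall choose $K$, $A$ and $2^J$, in this order, as large powers of $L$. These powers and all exponents $O(1)$ depend only on $d$ and $p$. Errors that are $O(R^{-M})$, with $M$ as large as we please, are called negligible and are omitted.

\smallskip\noindent{\bf Wave packets.}
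After a finite partition of $\psi$ and a rotation, $\widehat f$ is supported where $\xi_1>0$ and $\xi'/|\xi|$ lies in a small cube centred at $0$. Subdivide this cube dyadically down to side $\delta$. We denote the resulting cubes by $\tau$ and the smallest ones by $\theta$. Let $\omega_\tau$ be the unit vector over the centre of $\tau$. If $\tau$ has side $\rho$, put $B_\tau=B_{\omega_\tau}(\rho)$.

Choose real bump functions $\psi_\theta$, adapted to the sectors $\frac12\le|\xi|\le2$, $|\xi/|\xi|-\omega_\theta|\lesssim\delta$, with $\sum\psi_\theta^2=1$ on the support of $\widehat f$. Expanding each $\psi_\theta\widehat f$ in a Fourier series gives
\[
f=\sum_Pc_P\varphi_P,\qquad c_P=\langle f,\varphi_P\rangle,\qquad\widehat\varphi_P(\xi)=c\,\delta^{(1-d)/2}\psi_{\theta_P}(\xi)e^{-ix_P\cdot\xi}.
\]
Here $x_P$ runs through a lattice with spacing $\asymp1$ along $\omega_P=\omega_{\theta_P}$ and $\asymp1/\delta$ across it. Moreover, $\|\sum a_P\varphi_P\|_2^2\lesssim\sum|a_P|^2$ for any coefficients.

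Let $\zeta$ be a real Schwartz function with spectrum in $[-1,1]$ and $\zeta\ge1$ on $[1,2]$. Put
\[
u=\zeta(t/R)\,e^{-it|D|}f,\qquad\Phi_P=\zeta(t/R)\,e^{-it|D|}\varphi_P .
\]
We identify the index $P$ with the \emph{plank} $(x_P,0)+LB_{\theta_P}$, whose axis is $X_P(t)=(x_P+t\omega_P,t)$. Then $|\Phi_P|^2\lesssim\delta^{d-1}$, and $\Phi_P$ is negligible, with rapid decay, outside $P$. The packets with $|x_P|>2R$ or $|c_P|<R^{-M}$ have a negligible sum, and we discard them. This leaves $R^{O(1)}$ planks.

Two planks are \emph{neighbours} if they meet and their directions differ by at most $C\delta$, with $C$ large. A plank has $\lessapprox1$ neighbours, and by \eqref{eq:boxes} it lies in a bounded dilate of each of them.

\smallskip\noindent{\bf Levels.}
For a family $\QQ$ of planks put $e(\QQ)=\sum_{P\in\QQ}|c_P|^2$ and $\vol(\QQ)=|\bigcup_{P\in\QQ}P|$. Starting from a large $k$ and descending, let $\PP_k$ be a maximal family of planks not yet selected such that $e(\PP_k)\ge4^k\vol(\PP_k)$. This sorts the planks into $O(\log R)$ nonempty families; we ignore the empty ones. By maximality at the previous step,
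\begin{equation}\label{eq:Carleson}
e(\QQ)\le4^{k+1}\vol(\QQ)\qquad\text{for all }\QQ\subset\PP_k .
\end{equation}
Put $m_k=4^{-k}e(\PP_k)$, $\Omega_k=\bigcup_{P\in\PP_k}P$ and $u_k=\sum_{P\in\PP_k}c_P\Phi_P$. Then $1\le|\Omega_k|\le m_k\le4|\Omega_k|\le R^{O(1)}$.

If $P\in\PP_k$, then $M_{2\Lambda L}1_{\Omega_k}\ge(2\Lambda)^{-d-1}$ on the dilate $\Lambda P$. By Lemma~\ref{lem:max}, for $\Lambda\ge1$,
\begin{equation}\label{eq:halo}
\bigcup_{P\in\PP_k}\Lambda P\ \text{ and each of its time sections have measure }\lessapprox\Lambda^{O(1)}m_k .
\end{equation}
For $w\ge0$ let $w_P$ be the mean of $w$ on $P$. Apply \eqref{eq:Carleson} to $\{P:w_P>\alpha\}$ and integrate over $\alpha>0$. With H\"older's inequality and Lemma~\ref{lem:max} this gives
\begin{equation}\label{eq:embed}
\sum_{P\in\PP_k}|c_P|^2w_P\lesssim4^k\int_{\Omega_k}M_{2L}w\lessapprox4^km_k^{1-1/d}\|w\|_d .
\end{equation}
By duality, $\sum_{P\in\PP_k}|c_P|^21_P/|P|$ has $L_{q_0/2}$ norm $\lessapprox4^km_k^{2/q_0}$. Therefore (SF) and orthogonality give
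\begin{equation}\label{eq:uk}
\|u_k\|_{q_0}\lessapprox2^km_k^{1/q_0},\qquad\|u_k\|_2\lesssim2^km_k^{1/2}.
\end{equation}

By \eqref{eq:halo} at $t=0$ and H\"older's inequality, $\|\sum_{P\in\PP_k}c_P\varphi_P\|_p\lessapprox2^km_k^{1/p}$. Let $k_0$ maximize $2^km_k^{1/p}$. Since $\|f\|_p\ge R^{-1}$, we have $2^{-k_0}\le R^{O(1)}$. So we may multiply $f$ by $2^{-k_0}$ without affecting negligible terms, and assume $k_0=0$. With $m=m_0=e(\PP_0)$,
\begin{equation}\label{eq:level}
\|f\|_p\lessapprox m^{1/p},\qquad m_k\le2^{-pk}m\quad\text{for all }k .
\end{equation}
Let $\QQ_j$ consist of the planks of $\PP_0$ that have a neighbour in $\PP_j$. By \eqref{eq:Carleson} and \eqref{eq:halo},
\begin{equation}\label{eq:neigh}
e(\QQ_j)\lessapprox m_j .
\end{equation}

\smallskip\noindent{\bf The test function.}
Put $\Omega_j^*=\bigcup_{P\in\PP_j}K^4P$. Let $Y$ be the set on which the Hardy--Littlewood maximal function, in the variable $x_1$ alone, of $\sum_{j>0}m_j^{-1}1_{\Omega_j^*}$ exceeds $A/m$. The weak $(1,1)$ inequality and \eqref{eq:halo} give $|Y|\le K^{O(1)}m/A$.

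Call $t_0\in[R,2R]$ \emph{good} for $P\in\PP_0$ if, for every $0<r\le R$, at most half of $P\cap\{|t-t_0|\le r\}$ lies in $Y$. By the weak $(1,1)$ inequality in $t$, the proportion of times that are not good for $P$ is $\lessapprox|P\cap Y|/|P|$. By \eqref{eq:embed},
\[
\sum_{P\in\PP_0}|c_P|^2\,\frac{|P\cap Y|}{|P|}\le K^{O(1)}A^{-1/d}m .
\]
Taking for $A$ a large power of $K$, we obtain
\begin{equation}\label{eq:good}
\sum_{P\in\PP_0}|c_P|^2\,\frac{|\{t:t\text{ is good for }P\}|}{R}\ge\frac m2 .
\end{equation}

Let $Z_\tau$ be the set of points $X_P(t)$ with $P\in\PP_0$, $\theta_P\subset\tau$ and $t$ good for $P$. Let $\chi_\tau$ be the convolution of $1_{Z_\tau+K^2B_\tau}$ with a nonnegative Schwartz kernel of integral one, adapted to $KB_\tau$ and with spectrum in the polar set of $KB_\tau$. Then $0\le\chi_\tau\le1$. Up to negligible errors, $\chi_\tau$ equals $1$ on $Z_\tau$ and vanishes outside $Z_\tau+2K^2B_\tau$. It varies by $\lessapprox1/K$ on each time section of a plank $P$ with $\theta_P\subset\tau$. Define
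\[
v_\theta=\sum_{P\in\PP_0,\ \theta_P=\theta}c_P\Phi_P,\qquad W_\theta=\prod_{\tau\supset\theta}\chi_\tau,\qquad G=1_{[R,2R]}(t)\sum_\theta W_\theta v_\theta .
\]

If $\tau\supset\theta$ has side at most $\rho$, then by \eqref{eq:boxes} $CB_\tau$ contains $B_\theta\cap\{|t|\le1/(\rho\delta)\}$. Also $K$ is much larger than $\log R$. Hence any product of $v_\theta$ with distinct such functions $\chi_\tau$ has its spectrum in the set of $(\xi,\eta)$ with
\begin{equation}\label{eq:spectrum}
\xi=\alpha\omega_\theta+\xi^\perp,\qquad\alpha\asymp1,\qquad\xi^\perp\perp\omega_\theta,\qquad|\xi^\perp|\lesssim\delta,\qquad|\eta+\alpha|\lesssim\rho\delta .
\end{equation}
In particular the spatial spectra of the $W_\theta v_\theta$ have bounded overlap, and $\|G\|_2^2\lesssim m$.

\smallskip\noindent{\bf Correlation with $u$.}
In the term of $\int u\overline G$ that belongs to $P$, replace $W_\theta(x,t)$ by $W_\theta(X_P(t))$. Since $\int u\overline{\Phi_P}\dd x=\zeta(t/R)^2c_P$, the resulting sum is at least $m/3$ by \eqref{eq:good}.

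The function $(W_\theta-W_\theta(X_P(t)))\Phi_P$ has $L_2$ norm $\lessapprox1/K$. By its localization and its spatial spectrum, it interacts only with the packets of the neighbours of $P$. By the Cauchy--Schwarz inequality, \eqref{eq:neigh} and \eqref{eq:level}, the total error is
\[
\lessapprox\frac1K\sum_je(\QQ_j)^{1/2}e(\PP_j)^{1/2}\lessapprox\frac1K\Big(\sum_{j\le0}(m\,4^jm_j)^{1/2}+\sum_{j>0}2^jm_j\Big)\lesssim\frac mK .
\]
These losses do not involve $K$ or $A$. We now fix $K$ so large that
\begin{equation}\label{eq:corr}
\int|u|\,|G|\ge m/4 .
\end{equation}

\smallskip\noindent{\bf The dense levels.}
We claim that
\begin{equation}\label{eq:key}
\int_{\Omega_j}|G|^2\le K^{O(1)}A\,m_j\qquad\text{for }j>0 .
\end{equation}
Say that $\tau$ is \emph{related} to a plank $\tilde P$ if $\tau$ does not touch the cube of equal size containing $\theta_{\tilde P}$, while the parents of these two cubes touch or coincide. The $O(\log R)$ related cubes, together with the $\theta$ that touch or equal $\theta_{\tilde P}$, partition the set of directions. Let $\Omega_{j,\tau}$ be the union of the planks of $\PP_j$ to which $\tau$ is related.

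At each point of $\Omega_j$, choose a plank of $\PP_j$ containing it and split $G$ according to this partition. The cubes touching $\theta_{\tilde P}$ contribute only packets of $\QQ_j$. Thus
\begin{equation}\label{eq:Whitney}
\int_{\Omega_j}|G|^2\lessapprox e(\QQ_j)+\sum_\tau\int_{\Omega_{j,\tau}}\chi_\tau^2|F_\tau|^2,\qquad
F_\tau=\sum_{\theta\subset\tau}v_\theta\prod_{\theta\subset\tau'\subsetneq\tau}\chi_{\tau'} .
\end{equation}
We have used that the cutoffs belonging to the ancestors of $\tau$ are common factors, bounded by $1$.

Fix $\tau$, of side $\rho$, and a maximal $B_\tau$-separated subset $Z_\tau'$ of $Z_\tau$. The boxes $X+K^3B_\tau$, $X\in Z_\tau'$, cover the set where $\chi_\tau$ is not negligible. Fix $X\in Z'_\tau$ and put
\[
E(X)=\sum_{P\in\PP_0,\ \theta_P\subset\tau}|c_P|^2\,\frac{|\{t:P\text{ meets }X+K^4B_\tau\text{ at time }t\}|}{R}.
\]
We first estimate $F_\tau$ on null hyperplanes, and then cover $\Omega_{j,\tau}$ by such hyperplanes.

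\emph{Hyperplanes.} Let $\omega$ be the direction of a plank to which $\tau$ is related. Parametrize $\Sigma=\{x\cdot\omega-t=c\}$ by $x=y+(t+c)\omega$ with $y\perp\omega$. For $\theta\subset\tau$ write $\omega_\theta=\omega\cos\gamma+n\sin\gamma$, where $n\perp\omega$, $|n|=1$ and $\gamma\asymp\rho$. By \eqref{eq:spectrum}, the $\theta$-term of $F_\tau|_\Sigma$ has frequencies in $(y,t)$ of the form
\[
\big(\alpha n\sin\gamma+O(\delta),\ \ -\alpha(1-\cos\gamma)+O(\rho\delta)\big).
\]
Such a frequency determines $n$ up to $O(\delta/\rho)$ and $\tan(\gamma/2)$ up to $O(\delta)$. It therefore determines $\omega_\theta$ up to $O(\delta)$, and these spectra have bounded overlap. This remains true after multiplication by a band-limited Schwartz majorant of $\Sigma\cap(X+K^3B_\tau)$, which we may take to be negligible outside $X+K^4B_\tau$.

The $\theta$-term is bounded by $|v_\theta|$, and $|v_\theta|^2\lessapprox\delta^{d-1}\sum|c_P|^21_P$, the sum being over $P\in\PP_0$ with $\theta_P=\theta$. Since $\gamma\asymp\rho$, each time section of $P\cap\Sigma$ has $(d-1)$-dimensional measure $\lessapprox\rho^{-1}\delta^{2-d}$. Plancherel's theorem on $\Sigma$ gives
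\begin{equation}\label{eq:flux}
\int_{\Sigma\cap(X+K^3B_\tau)}|F_\tau|^2\,\frac{\mathrm dy\dd t}R\lessapprox\frac\delta\rho\,E(X).
\end{equation}

\emph{Covering.} Write $X=X_P(t_0)$, where $t_0$ is good for $P$. Let $V$ be the projection of $P\cap\{|t-t_0|\le1/(\rho\delta)\}$ to the variables $z=(x',t)$. The fibres of $P$ over $V$ have equal lengths. So, for $z$ in at least half of $V$, the fibre contains a point $X_z\notin Y$.

Consider the planks $\tilde P\in\PP_j$ to which $\tau$ is related and which meet $X+K^3B_\tau$. Write the central hyperplane $(x-x_{\tilde P})\cdot\omega_{\tilde P}=t$ of each as $x_1=\ell(z)$, and let $\mathcal S$ be the set of these $\ell$. By \eqref{eq:boxes}, the segments $[\ell(z)-1,\ell(z)+1]\times\{z\}$ lie in $\Omega_j^*$, and they lie within $O(K^3\rho/\delta)$ of $X_z$. Since $X_z\notin Y$, their union has length
\[
\lesssim K^3\,\frac\rho\delta\,\frac{Am_j}m .
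\]
Apply Lemma~\ref{lem:cover}. The box $X+K^3B_\tau$ projects into the concentric dilate $CK^3V$, on which $|\ell-\ell_i|\lesssim K^3\|\ell-\ell_i\|$. Hence $\Omega_{j,\tau}\cap(X+K^3B_\tau)$ is covered by the slabs $|x_1-\ell_i(z)|\lesssim K^3r_i$. Their total thickness is at most $K^{O(1)}(\rho/\delta)Am_j/m$.

Each slab is foliated by hyperplanes to which \eqref{eq:flux} applies. Therefore
\[
\int_{\Omega_{j,\tau}\cap(X+K^3B_\tau)}|F_\tau|^2\le K^{O(1)}\frac{Am_j}m\,E(X).
\]
For given $\tau$, a pair $(P,t)$ is counted in $E(X)$ for at most $K^{O(1)}$ points $X\in Z'_\tau$. Each $\theta_P$ lies in $O(\log R)$ cubes $\tau$. So $\sum_\tau\sum_XE(X)\le K^{O(1)}m$, and \eqref{eq:key} follows from \eqref{eq:Whitney} and \eqref{eq:neigh}.

\smallskip\noindent{\bf Conclusion.}
Put $u^-=\sum_{k\le J}u_k$ and $u^+=\sum_{j>J}u_j$. By \eqref{eq:uk}, \eqref{eq:key} and \eqref{eq:level},
\[
\int|u^+||G|\le K^{O(1)}A^{1/2}\sum_{j>J}2^jm_j\le K^{O(1)}A^{1/2}\,2^{-(p-1)J}m .
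\]
Since $p>1$, we can choose $J$ so that this is at most $m/16$. Now $|u|\le\min(|u|,2|u^-|)+2|u^+|$. Let $\|u\|_*$ be the $L_p$ norm of $u$ on $\{R\le t\le2R\}$, and define $\vartheta$ by $\frac12=\frac\vartheta p+\frac{1-\vartheta}{q_0}$. From \eqref{eq:corr}, the bound $\|G\|_2^2\lesssim m$ and H\"older's inequality we get
\[
m^{1/2}\lesssim\|u\|_*^{\vartheta}\,\|u^-\|_{q_0}^{1-\vartheta}.
\]
By \eqref{eq:uk} and \eqref{eq:level}, $\|u^-\|_{q_0}\lessapprox2^Jm^{1/q_0}$. Hence $\|f\|_p\lessapprox m^{1/p}\le L^{O(1)}\|u\|_*$. As $\eps$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spaces}]
We first prove that, for $f\in\Pi_\lambda$ and $1\le p\le\infty$,
\begin{equation}\label{eq:dyadic}
\lambda^{-s-b(p)-\eps}\|f\|_p\lesssim\|T_\beta f\|_p\lesssim\lambda^{-s+a(p)+\eps}\|f\|_p .
\end{equation}
For bounded $\lambda$ this holds because $T_\beta$ is injective on polynomials: $m_n(t)>0$ for $t$ near $1$. For large $\lambda$, Lemma~\ref{lem:wave} reduces it to
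\begin{align}
\|e^{\pm i\phi\A}f\|_{L_p(\Sd\times[0,4\pi])}&\lesssim\lambda^{a(p)+\eps}\|f\|_p,\label{eq:W+}\\
\|f\|_p&\lesssim\lambda^{b(p)+\eps}\sum_\pm\|e^{\pm i\phi\A}f\|_{L_p(\Sd\times I)}\label{eq:W-}
\end{align}
for some compact interval $I\subset(0,\pi)$.

Seeger, Sogge and Stein \cite{SSS} proved that $\|e^{i\phi\A}f\|_p\lesssim\lambda^{(d-1)|1/p-1/2|}\|f\|_p$ for $1<p<\infty$. By Nikolskii's inequality this extends to $p=1,\infty$ with a loss $\lambda^\eps$. It gives \eqref{eq:W+} for $p\le2$ and $p=\infty$, and \eqref{eq:W-} for $p\ge2$.

\smallskip\noindent{\bf Transfer to the sphere.}
We use Penrose's classical conformal map; see \cite{Hy} for a similar transfer to hyperbolic space. Write $\z=(z_0,z')$ and $\Theta=z_0+\cos\phi$. The map $(\z,\phi)\mapsto(x,t)=(z',\sin\phi)/\Theta$ is a diffeomorphism of $\{|\phi|<\pi,\ \Theta>0\}$ onto $\R^{d+1}$. It turns $U=\Theta^{(d-1)/2}\cos(\phi\A)F$ into a solution of $U_{tt}=\Delta U$ with $U_t(\cdot,0)=0$.

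Let $2<p<\infty$. Any $(\z,\phi)$ with $|\phi|<\pi$ lies in this chart if $\z$ is taken as the pole. So (LS), finite speed of propagation and compactness give the bound in \eqref{eq:W+} for $\cos(\phi\A)f$ on $|\phi|\le3\pi/4$. Convolution with $\kappa_\lambda$ or its conjugate gives it for $e^{\pm i\phi\A}f$ on $|\phi|\le\pi/2$. The operator $e^{i\pi\A}$ is a unimodular multiple of the antipodal reflection, so \eqref{eq:W+} follows.

Let $1<p<2$. Take $F=\chi f$, where $\chi$ is smooth and supported in $\{z_0>0\}$. Then $g=U(\cdot,0)$ is supported in the unit ball. The support of $U=\cos(t|D|)g$ in $\frac12\le t\le3$ is compact, so for a suitable $I$,
\[
\|U\|_{L_p(\R^d\times[1/2,3])}\lesssim\|\cos(\phi\A)(\chi f)\|_{L_p(\Sd\times I)}\lesssim\sum_\pm\|e^{\pm i\phi\A}f\|_{L_p(\Sd\times I)}=:\mathcal N_p .
\]
The last step is Egorov's theorem: the operators $e^{\pm i\phi\A}\chi e^{\mp i\phi\A}$ are pseudodifferential of order zero, and so are uniformly bounded on $L_p$.

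Let $g_R=\psi(D/R)g$ be the Littlewood--Paley pieces of $g$. Convolution in $t$ with $\overline{\kappa_R}$ gives $\|e^{-it|D|}g_R\|_{L_p(\R^d\times[1,2])}\lesssim\mathcal N_p+R^{-2}\|g\|_p$. After rescaling, Theorem~\ref{thm:reverse} yields
\[
\|g_R\|_p\lesssim R^\eps\mathcal N_p+R^{-1}\|f\|_p .
\]
Since $\|g\|_{W_p^{\pm2}(\R^d)}\lesssim\lambda^{\pm2}\|f\|_p$, the frequencies of $g$ outside $[\lambda^{1/2},\lambda^2]$ contribute $O(\lambda^{-1}\|f\|_p)$. Sum over the remaining dyadic $R$ and over a partition of unity. We obtain $\|f\|_p\lesssim\lambda^{2\eps}\mathcal N_p+\lambda^{-1/2}\|f\|_p$, which proves \eqref{eq:W-} for $1<p<2$.

Finally, $\mathcal N_\infty\lesssim\lambda^d\|f\|_1$, and hence
\[
\|f\|_1\le\|f\|_p\lesssim\lambda^\eps\mathcal N_1^{1/p}\big(\lambda^d\|f\|_1\big)^{1-1/p}.
\]
Taking $p$ close to $1$ gives \eqref{eq:W-} for $p=1$. This proves \eqref{eq:dyadic}.

\smallskip\noindent{\bf The inclusions.}
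Let $\sum_\lambda\psi(\A/\lambda)$ be a dyadic partition of the identity. Its terms commute with $T_\beta$. By \eqref{eq:dyadic} and duality, $\|\psi(\A/\lambda)T_\beta^*g\|_q\lesssim\lambda^{-s+a(p)+\eps}\|g\|_q$. Summing over $\lambda$ gives the right inclusion.

If $\gamma>s+b(p)$ and $f$ is a polynomial, then \eqref{eq:dyadic} gives
\[
|\langle f,F\rangle|\lesssim\sum_\lambda\lambda^{-\gamma}\|\psi(\A/\lambda)f\|_p\,\|\A^\gamma F\|_q\lesssim\|T_\beta f\|_p\,\|\A^\gamma F\|_q .
\]
For $q>1$ the Hahn--Banach theorem now yields $g$ with $T_\beta^*g=F$ and $\|g\|_q\lesssim\|\A^\gamma F\|_q$. The case $q=1$ follows from Sobolev's embedding and $\HH_{\beta,r}\subset\HH_{\beta,1}$, with $r$ close to $1$.

\smallskip\noindent{\bf Sharpness.}
By the closed graph theorem and duality, $W_q^\gamma\subset\HH_{\beta,q}$ implies $\|T_\beta f\|_p\gtrsim\lambda^{-\gamma}\|f\|_p$ on $\Pi_\lambda$. The opposite inclusion implies the opposite inequality. So it suffices to show that the ratio $\mathcal R(f)=\lambda^s\|T_\beta f\|_p/\|f\|_p$ reaches the orders $\lambda^{a(p)}$ and $\lambda^{-b(p)}$. Three examples do this.

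First, for a spherical harmonic Lemma~\ref{lem:wave} gives $\mathcal R(f)\asymp1$.

Second, let $\psi\ge0$ and let $k_\lambda$ be the kernel of $\psi(\A/\lambda)$ at a point $\x_0$. Then $\|k_\lambda\|_p\asymp\lambda^{d-d/p}$, and $T_\beta k_\lambda$ is $\psi(\A/\lambda)$ applied to $(\x_0\cdot\z-t)_+^{\beta-1}$. Split this function smoothly at $\x_0\cdot\z-t=1/\lambda$. Estimate the first part directly, using that $p$ is admissible, and apply a high power of $\A^2/\lambda^2$ to the second. This gives $\|T_\beta k_\lambda\|_p\lesssim\lambda^{1-\beta-1/p}$. The case $\beta=1$ and \eqref{eq:Tlow} show that
\[
\|e^{\pm i\phi\A}k_\lambda\|_{L_p(\Sd\times I)}\lesssim\lambda^{(d+1)/2-1/p}\qquad(1\le p\le\infty).
\]
Both sides are comparable for $p=2$, and hence for all $p$ by H\"older's inequality. Using \eqref{eq:Tlow} again, we get $\mathcal R(k_\lambda)\asymp\lambda^{(d-1)(1/p-1/2)}$.

Third, choose $\phi_0\in I$ such that $f=e^{-i\phi_0\A}k_\lambda$ has $\|f\|_p\lesssim\lambda^{(d+1)/2-1/p}$. Then $|e^{i\phi\A}f|\gtrsim\lambda^d$ within distance $c/\lambda$ of $(\x_0,\phi_0)$. By \eqref{eq:Tlow}, $\mathcal R(f)\gtrsim\lambda^{(d-1)/2-d/p}$.
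\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We use the usual fooling function. Among $2N$ disjoint caps of radius $cN^{-1/d}$, at least $N$ contain no point of $\mathcal P_N$. Let $F$ be a sum of smooth nonnegative bumps of height one on these caps. Then $\int F\dd\sigma_d\gtrsim1$, and $\|\A^\gamma F\|_\infty\lesssim N^{\gamma/d}$ for $\gamma>0$.

By Theorem~\ref{thm:spaces} with $q=\infty$, we have $F=T_\beta^*g$ with $\|g\|_\infty\lesssim N^{s/d+\eps}$. Both sides are continuous, so they agree everywhere. Therefore
\[
1\lesssim\Big|\frac1N\sum_jF(\x_j)-\int F\dd\sigma_d\Big|=\Big|\iint g\,\Delta_{\mathcal P_N,\beta}\dd\sigma_d\dd t\Big|\lesssim N^{s/d+\eps}\|\Delta_{\mathcal P_N,\beta}\|_1 .\qedhere
\]
\end{proof}

For the proof of Theorem~\ref{thm:upper} we need a construction and one more lemma. From now on $N$ is large, $|\Sd|$ is the area of the sphere, and
\[
\alpha=\frac12+\frac1{2d},\qquad h=\big(|\Sd|/N\big)^{1/d},\qquad\delta=\sqrt h .
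\]
Thus $\delta^{d+1}\asymp N^{-\alpha}$. Let $A$ be a large parameter with $A\le\log N$. Implied constants do not depend on $A$ unless indicated.

Let $Q$ run through the Voronoi cells of a maximal $\delta$-separated subset of $\Sd$. Choose smooth functions $0\le\chi_Q\le1$, supported inside $Q$ and equal to $1$ at distance at least $\delta/A$ from $\partial Q$, with derivatives of order $j$ of size $O((A/\delta)^j)$. For each cell we shall choose
\begin{itemize}
\item a point $\x_Q\in Q$ and a shift $w_Q\in\R^d/\mathbb Z^d$;
\item a \emph{frame} $F_Q$, that is, a volume preserving linear map of $\R^d$ onto $\x_Q^\perp$ with $\|F_Q^{\pm1}\|\lesssim1$.
\end{itemize}
We use the orthogonal projection $y$ onto $\x_Q^\perp$ as a coordinate on $Q$. Let $\psi\ge0$ be smooth, of integral one and supported in the unit ball of $\R^d$. Let $\Psi$ be the $\mathbb Z^d$-periodization of $A^d\psi(A\,\cdot)$. Define a measure $\mu$ by
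\begin{equation}\label{eq:mu}
\mu-\sigma_d=\frac1{|\Sd|}\sum_Q\chi_Q\Big[\Psi\Big(\frac{F_Q^Ty}h+w_Q\Big)-1\Big]\mathrm dy
=\frac1{|\Sd|}\sum_{k\ne0}\widehat\Psi(k)\sum_Qe^{2\pi ik\cdot w_Q}\mu_{Q,k},
\end{equation}
where $\mu_{Q,k}=\chi_Q\,e^{2\pi i(F_Qk)\cdot y/h}\dd y$. We have $|\widehat\Psi(k)|\lesssim(1+|k|/A)^{-M}$ for every $M$.

Since $\mathrm dy\le|\Sd|\dd\sigma_d$, the measure $\mu$ is the sum of the bumps coming from $\Psi$ and a positive measure. Each bump inside $\{\chi_Q=1\}$ has mass exactly $1/N$ and diameter $O(h/A)$. Every cell has $O(1)$ faces, so there are at least $N(1-O(1/A))$ such bumps. We keep $N-n$ of them, where $n\asymp N/A$. The rest of $\mu$ is a positive measure. Its mass is $n/N+O(N^{-2})$, because integration by parts shows that $\mu_{Q,k}(\Sd)=O(\delta^d(A\delta)^M)$ for every $M$.

We form $\mathcal P_N$ by choosing one random point from each kept bump, independently and according to its density. We add $n$ points that approximate the normalized rest, as in Proposition~\ref{prop:approx}. Since $(n/N)\,n^{-\alpha}\lesssim A^{-1/4}N^{-\alpha}$, the rest contributes to the discrepancy
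\begin{equation}\label{eq:rest}
O(A^{-1/4}N^{-\alpha})\ \text{ in }L_2,\qquad\text{or}\qquad O\big(A^{-1/4}N^{-\alpha}\sqrt{\log N}\big)\ \text{ in }L_\infty,
\end{equation}
according to which part of that proposition we use.

\begin{lem}\label{lem:osc}
Let $k\ne0$, $v=F_Qk/|F_Qk|$ and $0\le r\le\pi$. Then, uniformly in $k$,
\[
|\mu_{Q,k}(C(\z;\cos r))|\lesssim A^{d+2}\delta^{d+1}\sum_\pm\Big(1+\frac{|\z-(\x_Q\cos r\pm v\sin r)|}\delta\Big)^{-d-1}.
\]
\end{lem}

\begin{proof}
If the boundary of the cap misses $Q$, the left side is $0$ or $|\mu_{Q,k}(\Sd)|$, and the bound above with $M=d+2$ suffices. Otherwise the geodesic distance from $\z$ to $\x_Q$ is $r+O(\delta)$. Write $\z=z_0\x_Q+z_1v+\rho e$, where $\rho\ge0$ and $e$ is a unit vector orthogonal to $\x_Q$ and $v$. For one of the two signs, $|\z-(\x_Q\cos r\pm v\sin r)|\lesssim\rho+\delta$.

Put $y_1=y\cdot v$ and $y_2=y\cdot e$. The cap is $\{g\ge\cos r\}$, where $g(y)=z_0\sqrt{1-|y|^2}+z_1y_1+\rho y_2$. Each line in the $y_1$ direction meets it in at most two intervals. One integration by parts along these lines gives the bound $O(Ah\delta^{d-1})=O(A\delta^{d+1})$. This suffices if $\rho\lesssim\delta$.

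If $\rho\ge C\delta$, then $\partial_2g\asymp\rho$ on $Q$. The vector field $\partial_1-(\partial_1g/\partial_2g)\partial_2$ annihilates $g$, so we may integrate by parts with it without boundary terms. The derivatives of order $j$ of its coefficients are $O(\rho^{-1}\delta^{-j})$. Each integration therefore gains a factor $O(Ah/(\delta\rho))=O(A\delta/\rho)$. Do this $d+1$ times, and then integrate along lines as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
{\bf Part (a).} Fix $A$, and let $F$ be the frame field of Proposition~\ref{prop:frames}. Choose all $\x_Q\in Q$ and all $w_Q$ independently and uniformly at random, and put $F_Q=F(\x_Q)$. Let
\[
S_k(\z,r)=N^\alpha\sum_Qe^{2\pi ik\cdot w_Q}\mu_{Q,k}(C(\z;\cos r)).
\]
The terms are independent and have mean zero. By Lemma~\ref{lem:osc}, for measurable $H\subset\Sd\times(0,\pi)$,
\[
\mathbb E\int_H|S_k|^2\lesssim_A\sum_\pm\int_0^\pi\!\!\int_{\Sd}\bigg[\int_{\Sd}\frac{\delta^{-d}\,1_H(\z,r)\dd\sigma_d(\z)}{(1+|\z-\gamma_{\pm k}(\x,r)|/\delta)^{2d+2}}\bigg]\mathrm d\sigma_d(\x)\dd r,
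\]
where $\gamma_k$ is defined in \eqref{eq:gamma}. The bracket is bounded, so $\mathbb E\|S_k\|_2^2\lesssim_A1$.

Given $\eta>0$, let $E$ be the union of the open sets provided by Proposition~\ref{prop:frames} for $k$ and $-k$. Take for $H$ the complement of $E$. As $N\to\infty$, the bracket tends to zero whenever $(\gamma_{\pm k}(\x,r),r)\in E$. Using H\"older's inequality on $E$, we obtain
\[
\limsup_{N\to\infty}\mathbb E\|S_k\|_p\lesssim_A\eta^{1/2}+\eta^{1/p-1/2}.
\]
Thus $\mathbb E\|S_k\|_p\to0$ for each $k$, with a bound uniform in $k$. By \eqref{eq:mu} and dominated convergence, we can choose $\mu$ so that $(\mu-\sigma_d)(C(\z;t))$ has $L_p$ norm $o(N^{-\alpha})$.

By \eqref{eq:variance}, the error of sampling the kept bumps has expected squared $L_2$ norm $O(h/(AN))=O(A^{-1}N^{-2\alpha})$. With \eqref{eq:rest} we get $\limsup N^\alpha D_{p,1}(N)\lesssim A^{-1/4}$. Now let $A\to\infty$.

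\smallskip\noindent{\bf Part (b).} Write $\R^{d+1}=\R e_0\oplus\R^d$. Let $a\in\R^d$ be the unit vector proportional to $(1,2^{1/d},\dots,2^{(d-1)/d})$. Taking norms in $\mathbb Q(2^{1/d})$ shows that $|a\cdot k|\gtrsim|k|^{1-d}$ for $k\in\mathbb Z^d\setminus\{0\}$. Since $d-1$ is even, there is a skew-symmetric $J$ that vanishes on $e_0$ and $a$ and is an isometry of their orthogonal complement. Define skew-symmetric matrices, linear in $k$, by
\[
M_k\x=(\x\cdot e_0)\,k-(\x\cdot k)\,e_0+(a\cdot k)J\x .
\]
From $M_k\x$ one recovers the components of $\x$ along $e_0$, along $\{e_0,a\}^\perp$ and along $a$, in this order, dividing each time by $a\cdot k$. Hence $M_k$ has condition number $\kappa\lesssim(|k|/|a\cdot k|)^3\lesssim|k|^{3d}$.

Since $M_ke_0=k$, suitable scalar multiples of the maps $k\mapsto M_k\x$ are frames for all $\x$ in a fixed cap about $e_0$. Cover $\Sd$ by finitely many rotated copies of this cap and its frames. Let $\x_Q$ be the centre of $Q$, and take $F_Q$ from a copy that contains $\x_Q$.

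We claim that for every real $r$ the map $\z(\x)=\x\cos r+(M_k\x/|M_k\x|)\sin r$ satisfies
\begin{equation}\label{eq:expand}
|\x-\tilde\x|\le5\kappa^3\,|\z(\x)-\z(\tilde\x)| .
\end{equation}
Put $M=M_k/\|M_k\|$ and $\mathbf y=\x/|M\x|$, so that $1\le|\mathbf y|\le\kappa$. Let $[\x],[\mathbf y],[\z]$ denote the differences of the values at $\x$ and $\tilde\x$. Then
\[
[\x]\cdot[\mathbf y]=(|\mathbf y|+|\tilde{\mathbf y}|)(1-\x\cdot\tilde\x)\ge|[\x]|^2,\qquad|[\x]|\le|[\mathbf y]|\le2\kappa^2|[\x]| .
\]
Take the inner product of $[\z]=[\x]\cos r+M[\mathbf y]\sin r$ with $[\mathbf y]$. As $M$ is skew, we get $|\cos r|\,|[\x]|\le2\kappa^2|[\z]|$. Consequently
\[
|\sin r|\,|[\x]|\le\kappa\,\big|[\z]-[\x]\cos r\big|\le3\kappa^3|[\z]| .
\]
Adding the last two inequalities proves \eqref{eq:expand}.

The images of the centres in each copy are therefore $\gtrsim\delta\kappa^{-3}$ apart. By Lemma~\ref{lem:osc} and \eqref{eq:mu}, there is $C_0=C_0(d)$ such that
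\begin{equation}\label{eq:mean}
\sup_{\z,t}|(\mu-\sigma_d)(C(\z;t))|\lesssim A^{d+2}\delta^{d+1}\sum_{k\ne0}|\widehat\Psi(k)|\,|k|^{9d^2}\lesssim A^{C_0}N^{-\alpha}.
\end{equation}

The kept bumps that are cut by the boundary of $C(\z;t)$ lie in a zone $|\x\cdot\z-t|\lesssim h/A$. By \eqref{eq:mean} this zone has $\mu$-measure $O(h/A)$, so there are $O(Nh/A)$ of them. By Hoeffding's inequality, for any fixed $M$ the sampling error for this cap is $O(A^{-1/2}N^{-\alpha}\sqrt{\log N})$ with probability at least $1-N^{-M}$.

There is a family of $N^{O(1)}$ caps, including the empty one, such that every cap lies between two members whose $\sigma_d$-measures differ by at most $N^{-2}$. Since $\mu\lesssim A^d\sigma_d$, some sample satisfies the bound for all caps at once. With \eqref{eq:rest} and \eqref{eq:mean} we obtain
\[
D_{\infty,1}(N)\lesssim N^{-\alpha}\big(A^{C_0}+A^{-1/4}\sqrt{\log N}\big).
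\]
The choice $A=(\log N)^{1/(4C_0)}$ completes the proof.
\end{proof}

\appendix
\section{Auxiliary results}

The first result is standard; we include the argument for completeness.

\begin{prop}\label{prop:approx}
Let $\varrho$ be an absolutely continuous probability measure on $\Sd$, and let $n\ge2$. There are $n$ points whose cap discrepancy relative to $\varrho$ is $O(n^{-\alpha})$ in $L_2$. There are also $n$ points for which it is $O(n^{-\alpha}\sqrt{\log n})$ in $L_\infty$. The constants depend only on $d$.
\end{prop}

\begin{proof}
The pairs $(\z,t)$ whose cap splits a given set $S$ have measure at most $\operatorname{diam}S$. Hence, if measures of mass $1/n$ on sets $S_i$ are replaced by independent sample points, then
\begin{equation}\label{eq:variance}
\mathbb E\|\text{error}\|_2^2\le n^{-2}\sum_i\operatorname{diam}S_i .
\end{equation}
Hilbert's curve provides a surjection $[0,1]\to\Sd$ that is H\"older continuous of order $1/d$. Lift $\varrho$ to $[0,1]$ by a Borel section and cut it into $n$ consecutive parts of equal mass. Their images satisfy $\sum\operatorname{diam}S_i\lesssim n^{1-1/d}$. This proves the first assertion.

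Any $m$ caps divide $\Sd$ into $O(m^d)$ classes. By the theorem of Matou\v sek, Welzl and Wernisch \cite{MWW}, any $2l$ points can therefore be split into two halves whose counts in every cap differ by $O(l^{1-\alpha}\sqrt{\log l})$. Start with $2^jn$ points whose discrepancy relative to $\varrho$ is at most $1/n$; random points will do if $j$ is large. Halve $j$ times and sum the errors.
\end{proof}

Let $F(\x):\R^d\to\x^\perp$ be a measurable field of isometries. For $k\in\mathbb Z^d\setminus\{0\}$ put
\begin{equation}\label{eq:gamma}
\gamma_k(\x,r)=\x\cos r+\frac{F(\x)k}{|k|}\sin r .
\end{equation}

\begin{prop}\label{prop:frames}
There is a field $F$ with the following property. For every $k\neq0$ and $\eta>0$ there is an open set $E\subset\Sd\times(0,\pi)$ of measure less than $\eta$ such that $(\gamma_k(\x,r),r)\in E$ for all $(\x,r)$ outside a set of measure less than $\eta$.
\end{prop}

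\begin{proof}
With convergence in measure, the fields form a complete metric space. For fixed $k$ and $\eta$, the fields with the stated property form an open set, by Fatou's lemma. By Baire's theorem it suffices to show that this set is dense.

Let $b$ be the $1$-periodic function with $b(\sum a_j4^{-j})=\sum(a_j\bmod2)4^{-j}$ for digits $a_j\in\{0,1,2,3\}$. Its graph over a period lies in a linear image of the four-corner Cantor set. By Besicovitch's projection theorem \cite[Chapter 18]{Ma}, the closure of $\{y+u\,b(y):|y|\le1\}$ is a null set for almost every $u$.

Let a field $F$ and a small $\eps>0$ be given, and put $v=Fk/|k|$. Divide $\Sd$ into finitely many measurable pieces on each of which $\x$ and $v(\x)$ vary by at most $\eps$. Since $d\ge2$, each piece has a unit vector $e$ with $|\x\cdot e|\le\eps$ and $|v(\x)\cdot e|\le\eps$ on it. Rotate each frame by an angle $O(\eps)$ so that $v(\x)\cdot e=\eps\,b(\x\cdot e)$. On this piece, with $y=\x\cdot e$,
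\[
\gamma_k(\x,r)\cdot e=\big(y+\eps\,b(y)\tan r\big)\cos r .
\]
By Fubini's theorem, the points $(\gamma_k(\x,r),r)$ now lie in a null set. Any open set of measure less than $\eta$ that contains this null set will serve as $E$.
\end{proof}

\end{document}
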